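\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\mathbf d}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Parabolic $p$-Laplacian in non-divergence form]{H\"older regularity and Harnack inequality for the parabolic $p$-Laplacian in non-divergence form along H\"ormander vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local H\"older regularity for viscosity solutions of
$$\p_t u=|Xu|^{p-2}\sum_{i,j}a_{ij}(x,t)X_iX_ju,\qquad 1<p<\infty,$$
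where $X_1,\dots,X_q$ are arbitrary H\"ormander vector fields and $a$ is only measurable, bounded and uniformly elliptic. For $p\ge2$ we also prove an intrinsic Harnack inequality. Both results persist for general growth, and when ellipticity is lost where the gradient is small.
\end{abstract}
\maketitle

\section{Introduction}

This paper develops a Krylov--Safonov theory for degenerate and singular parabolic equations of $p$-Laplacian type in the Heisenberg group and, more generally, along any system of H\"ormander vector fields. It covers the whole range $1<p<\infty$, and it uses neither a divergence structure nor any continuity of the coefficients.

Let $X_1,\dots,X_q$ be smooth vector fields on an open set $\Omega\subset\R^n$ whose iterated commutators span $\R^n$ at every point. In subcylinders of $\Omega\times\R$ we study
\begin{equation}\label{main}
\p_tu=G(|Xu|)\Big(\sum_{i,j=1}^q a_{ij}(x,t)X_iX_ju+\sum_{i=1}^q b_i(x,t)X_iu\Big)+f(x,t),
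\end{equation}
where $Xu=(X_1u,\dots,X_qu)$. The prototype is
\begin{equation}\label{model}
\p_tu=|Xu|^{p-2}\sum_{i,j=1}^q a_{ij}(x,t)X_iX_ju .
\end{equation}
In the Heisenberg group, the choice $a=\mathrm{Id}+(p-2)|Xu|^{-2}Xu\otimes Xu$ gives the parabolic $p$-Laplacian. For that equation Capogna, Citti and Zhong \cite{CCZ} proved Lipschitz estimates in the range $2\le p\le4$, building on \cite{CCG,Z}. Their arguments differentiate the equation and integrate by parts, and neither operation is available for \eqref{model} with rough $a$.

We write $d$ for the Carnot--Carath\'eodory distance, $B(x,r)$ for its open balls, $\bar B(x,r)=\{d(\cdot,x)\le r\}$, and $X^2u=(X_iX_ju)_{ij}$.

\medskip
\noindent{\bf Structural assumptions.} The function $g(s)=sG(s)$ is positive and $C^1$ on $(0,\infty)$, and
\begin{equation}\label{growth}
p_1-1\le \frac{sg'(s)}{g(s)}\le p_2-1,\qquad 1<p_1\le p_2<\infty .
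\end{equation}
The matrix $a$ is symmetric, and for some $0<\lambda\le\Lambda$ and $\gamma,F\ge0$,
\begin{equation}\label{structure}
0\le a\le\Lambda,\quad |b|\le\Lambda,\quad |f|\le F\ \text{ everywhere},\qquad a\ge\lambda\ \text{ where }|Xu|>\gamma .
\end{equation}
Thus the equation may be degenerate for some gradients and singular for others, and it need not be parabolic where $|Xu|\le\gamma$. The regularization $G(s)=(\delta+s^2)^{(p-2)/2}$ of \cite{CCZ} satisfies \eqref{growth} uniformly in $\delta$.

Let $L_{a,b}=\sum a_{ij}X_iX_j+\sum b_iX_i$. Denote by $\cP^+\varphi$ and $\cP^-\varphi$ the maximum and the minimum of $L_{a,b}\varphi$ over $\lambda\le a\le\Lambda$, $|b|\le\Lambda$, and by $\cP_0^-\varphi$ the minimum over $0\le a\le\Lambda$, $|b|\le\Lambda$.

\begin{dfn}\label{def}
A continuous function $u$ on a cylinder is a \emph{supersolution} if the following holds. Suppose that $\varphi\in C^2$ and that $u-\varphi$ has a local minimum, among points with time $\le t$, at a point $(x,t)$ off the parabolic boundary. Then, at $(x,t)$,
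\begin{itemize}
\item[(i)] $\p_t\varphi\ge G(|X\varphi|)\,\cP^-\varphi$ if $|X\varphi|>\gamma$;
\item[(ii)] $\p_t\varphi\ge G(|X\varphi|)\,\cP_0^-\varphi$ if $X\varphi\ne0$;
\item[(iii)] $\p_t\varphi\ge0$ if $\varphi$ depends on time alone.
\end{itemize}
It is a \emph{solution} if $u+Ft$ and $-u+Ft$ are supersolutions.
\end{dfn}

When $G$ is bounded near $0$, classical and viscosity solutions of \eqref{main} have these properties. When it is not, (iii) is all we ask at points where $X\varphi=0$. The definition also covers fully nonlinear equations $\p_tu=|Xu|^{p-2}\mathcal F(x,t,X^2u)$, with $\mathcal F$ uniformly elliptic in the symmetrized Hessian and $\mathcal F(x,t,0)=0$.

The natural time scale for an oscillation $\omega$ on a ball of radius $r$ is
$$\tau(\omega,r)=\frac{r^2}{G(\omega/r)}=\frac{\omega r}{g(\omega/r)},$$
which equals $\omega^{2-p}r^p$ for \eqref{model}. Fix $\Omega_0\Subset\Omega$. A constant is \emph{structural} if it depends only on the vector fields, $\Omega_0$, $\lambda$, $\Lambda$, $p_1$ and $p_2$. Our main results are the following.

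\begin{thrm}\label{holder}
There are structural constants $\alpha\in(0,1)$ and $C,R_0>0$ with this property. Let $x_0\in\Omega_0$, $R\le R_0$, $\omega>0$ and $\tau=\tau(\omega,R)$. Let $u$ be a solution in $Q=B(x_0,R)\times(t_0-\tau,t_0]$, and suppose that $\operatorname{osc}_Qu$, $\gamma R$ and $F\tau$ are at most $\omega$. Then
$$|u(x,t)-u(y,s)|\le C\omega\Big(\frac{d(x,y)}{R}+\frac{|t-s|}{\tau}\Big)^{\alpha}$$
for all $(x,t),(y,s)\in B(x_0,R/2)\times(t_0-\tau/2,t_0]$. In particular, every solution is locally H\"older continuous.
\end{thrm}

\begin{thrm}\label{harnack}
Let $p_1\ge2$ and $F=0$. There are structural constants $N,C,R_0>0$ with this property. Let $x_0\in\Omega_0$, $r\le R_0$, $\omega>0$ and $\tau=\tau(\omega,r)$. If $u\ge0$ is a solution in $B(x_0,Nr)\times[t_0-\tau,t_0+N\tau]$ and $u(x_0,t_0)=\omega\ge C\gamma r$, then
$$u(x_0,t_0)\le C\inf_{B(x_0,r)}u(\cdot,t_0+N\tau).$$
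\end{thrm}

H\"older continuity is the best one can expect, since Lipschitz estimates fail already for stationary solutions in $\R^3$ \cite{Saf}. Some restriction on $p$ is also needed in Theorem \ref{harnack}, even for the Euclidean $p$-Laplacian \cite{DB}.

In $\R^n$, the case $G=1$, $\gamma=0$ is the theorem of Krylov and Safonov \cite{KS}, and the divergence form theory for $p\neq 2$ is presented in \cite{DB,DGV}. The closest earlier work is that of Arya and Julin \cite{AJ}, who proved the intrinsic Harnack inequality for \eqref{model} in $\R^n$ when $p>2$. Elliptic equations in $\R^n$ that hold only for large gradients were treated by Imbert and Silvestre \cite{IS}. We do not know of a proof of Theorem \ref{holder}, even in $\R^n$, for all $1<p<2$, for mixed growth, or for time-dependent solutions with $\gamma>0$.

For non-commuting vector fields, the work on the $p$-Laplacian \cite{Z,MZ,CM,CCG,CCZ} concerns the divergence form. In non-divergence form, linear equations have been studied with H\"older continuous coefficients \cite{BBLU} and under Cordes--Landis conditions \cite{GT,AGT}; the obstacle has been the lack of an Aleksandrov maximum principle. Very recently, Aleksandrov-type estimates and Harnack inequalities were obtained for linear kinetic equations with measurable coefficients \cite{HZ,LMM,LMMNSZ}. Those papers are the closest relatives of our Section \ref{entropy}, although we do not use them. Our subject is the nonlinear problem, and we claim no priority for the linear case $G=1$, $\gamma=0$.

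The proof has three ingredients. The first is an entropy bound for nonnegative solutions of the adjoint of a linear equation. It tolerates first order errors, and so by duality it produces barriers with \emph{small horizontal gradient}. Such barriers can be added to a test function without changing the size of $G$. Adjoint solutions were used in the linear theory by Fabes and Stroock \cite{FS}. The principle that the coefficients are nearly constant at most scales, relative to the adjoint solution, is a quantitative form of an idea of De Philippis and Rindler \cite{DR}, in the spirit of \cite{FKP}.

The second ingredient is a De Giorgi-type lemma. We slide a profile for which every contact away from the vertex is nondegenerate at its own scale; compare \cite{Sav,IS,AJ}. The third is a covering argument that expands positivity, in the sense of \cite{DGV}, up to a \emph{prescribed} time. It replaces the stacked cylinders of \cite{KS}, which finite time extinction rules out when $p<2$.

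Section \ref{distance} constructs a regularized distance, which Section \ref{barriers} uses to build barriers. Section \ref{entropy} contains the entropy bound and Section \ref{positivity} the expansion of positivity. Theorems \ref{holder} and \ref{harnack} are proved in Sections \ref{proofholder} and \ref{proofharnack}.

\section{Approximating the distance via regularizations}\label{distance}

From now on $c$ and $C$ denote positive structural constants, and $A\approx B$ means $cB\le A\le CB$. All balls lie in a fixed compact neighborhood of $\overline{\Omega_0}$. Their radii are at most $1$, and small enough for geodesics to exist and for the results of this section to apply. This determines $R_0$.

Let $U$ be the unit ball of $\R^n$. We recall the scaling theorem of Nagel, Stein and Wainger.

\begin{thrm}[\cite{NSW}; see also {\cite[Section 7.1]{SS}}]\label{nsw}
One has $|B(x,2r)|\le C|B(x,r)|$. There are structural $\kappa\ge1$, $\mathsf s\ge2$ and smooth embeddings $\Theta=\Theta_{x,r}:U\to B(x,\kappa r)$, with $\Theta(0)=x$, such that, uniformly in $x$ and $r$:
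\begin{itemize}
\item[(a)] $B(x,5r)\subset\Theta(\frac14U)$ and $d(\Theta z,\Theta z')\le Cr|z-z'|^{1/\mathsf s}$;
\item[(b)] the pullbacks $Y_i$ of $rX_i$ are bounded in every $C^k(U)$, and their commutators of length at most $\mathsf s$ span $\R^n$ uniformly;
\item[(c)] $|\det D\Theta|\approx|B(x,r)|$.
\end{itemize}
\end{thrm}

If $Y$ is the pullback of a rescaled commutator $Z$, then $Y\log|\det D\Theta|=(\operatorname{div}Z)\circ\Theta-\operatorname{div}Y$. Hence $\log|\det D\Theta|$ has bounded gradient. Lifting horizontal curves and using (b), we also get
\begin{equation}\label{lift}
B(\Theta z,\rho r)\subset\Theta(z+C\rho U)\qquad\text{for } z\in\tfrac34U,\ \rho\le c .
\end{equation}

The distance need not be semiconcave, and smooth gauges may have characteristic points. The following substitute has neither defect.

\begin{lemma}\label{regdist}
For every $y$ there is a continuous function $D=D_y$, defined on a ball of structural radius about $y$, with $|D-d(\cdot,y)|\le d(\cdot,y)/100$ and the following property. If $\rho=d(x,y)>0$, there is a smooth function $\phi$ on $\bar B(x,c_0\rho)$ such that $\phi(x)=D(x)$ and
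\begin{equation}\label{support}
\phi-D\ge c\rho\Big(\frac{d(\cdot,x)}{\rho}\Big)^{2\mathsf s},\quad \frac\rho2\le\phi\le2\rho,\quad \frac14\le|X\phi|\le4,\quad |X^2\phi|\le\frac C\rho .
\end{equation}
Here $c_0\le1/10$ is structural.
\end{lemma}

\begin{proof}
We first work at one scale $r$. Let $\Theta=\Theta_{y,r}$ and $\hat d=d(\Theta\,\cdot,y)/r$. For $z\in\frac14U$ put
$$\hat\psi(z)=\min_{z'\in\frac12\bar U}\Big(\hat d(z')+\frac{|z-z'|^2}{\epsilon}\Big).$$
By (a), a minimizer satisfies $|z-z'|^2/\epsilon\le C|z-z'|^{1/\mathsf s}$, so both sides tend to $0$ uniformly as $\epsilon\to0$. For small $\epsilon$ we thus have $0\le\hat d-\hat\psi\le10^{-4}$, and $z'$ is an interior point, different from $0$ if $\hat d(z)\ge1/4$.

In that case $\hat d$ is touched from below at $z'$ by a smooth function with gradient $\xi=2(z-z')/\epsilon$. The distance from $y$ is $1$-Lipschitz and decreases at unit speed along a geodesic to $y$. Hence $\sum_i(Y_i(z')\cdot\xi)^2=1$. Since $|z-z'||\xi|\to0$, we can fix a structural $\epsilon$ such that $1/4\le\sum_i(Y_i(z)\cdot\xi)^2\le4$. The function
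$$\hat\phi=\hat d(z')+|\cdot-z'|^2/\epsilon+|\cdot-z|^2$$
has gradient $\xi$ at $z$. It satisfies $\hat\phi\ge\hat\psi+|\cdot-z|^2$, with equality at $z$. Set $\psi_r=r\hat\psi\circ\Theta^{-1}$ and $\phi_r=r\hat\phi\circ\Theta^{-1}$.

To glue the scales, let $H_r(s)=s+(s-r)^2/(100r)$ and
$$D(x)=\min\big\{H_r(\psi_r(x)):\ r\in2^{\mathbb Z},\ r/4\le d(x,y)\le4r\big\}.$$
With $\rho=d(x,y)$ we have
$$\Big|\frac{H_r(\psi_r(x))}{\rho}-1-\frac1{100}\Big(\frac\rho r+\frac r\rho-2\Big)\Big|\le5\cdot10^{-4}.$$
The inner bracket is less than $1/8$ for some dyadic $r$, and at least $4/3$ if $\rho/r\notin(1/3,3)$. So $|D(x)-\rho|\le\rho/100$, and every minimizing $r$ has $\rho/r\in(1/3,3)$. Such an $r$ remains admissible on $B(x,\rho/10)$, and $D$ is continuous.

Take $\phi=H_r(\phi_r)$ for a minimizing $r$. Since $H_r'\ge0.98$ on $[0,\infty)$, the first inequality in \eqref{support} follows from (a), and the last one from (b). As $1/3\le|X\phi(x)|\le3$, the remaining two hold if $c_0$ is small.
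\end{proof}

\section{Preliminary barrier estimates}\label{barriers}

By \eqref{growth}, for $A\ge1$,
\begin{equation}\label{tau}
A^{p_1}\le\frac{\tau(\omega,Ar)}{\tau(\omega,r)}\le A^{p_2},\qquad A^{2-p_2}\le\frac{\tau(A\omega,r)}{\tau(\omega,r)}\le A^{2-p_1}.
\end{equation}
For $\nu>0$ define the profile $\Psi=\Psi_\nu$ by $\Psi(0)=0$ and $g(\Psi'(\rho))=\nu\rho$. Then
\begin{equation}\label{profile}
\frac1{p_2-1}\le\frac{\rho\Psi''}{\Psi'}\le\frac1{p_1-1},\qquad \Psi\approx\rho\Psi',\qquad \tau(\Psi(\rho),\rho)\approx\frac{\Psi(\rho)}{\nu}.
\end{equation}
Moreover $\Psi(\rho)=o(\rho)$ as $\rho\to0$, and $\Psi_{A\nu}\ge A^{1/(p_2-1)}\Psi_\nu$ for $A\ge1$. Note also that if $u$ is a supersolution, so is $\min(u,\omega)$ for any constant $\omega$.

The first lemma says that minima cannot decrease quickly. It uses only conditions (ii) and (iii). The treatment of the vertex adapts an argument from \cite{BG}.

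\begin{lemma}\label{slow}
Let $u$ be a supersolution in $\bar B(y,r)\times[t_1,t_2]$, and let
$$m(t)=\min_{\bar B(y,r)}\big(u(\cdot,t)+\Psi_\nu(D_y)\big).$$
If this minimum is never attained on $\{d(\cdot,y)=r\}$, then $m(t)+C_1\nu t$ is nondecreasing, where $C_1$ is structural.
\end{lemma}

\begin{proof}
Suppose that $u+\Psi_{\nu'}(D_{y'})+Kt$ has a local minimum, relative to the past, at a point $(x,t)$ with $x\ne y'$. Let $\phi$ be given by Lemma \ref{regdist} and $\rho=d(x,y')$. Condition (ii) for the test function $-\Psi_{\nu'}(\phi)-Kt$, together with \eqref{support} and \eqref{profile}, gives
\begin{equation}\label{offvertex}
K\le C\,g(\Psi'_{\nu'}(\rho))/\rho=C\nu' .
\end{equation}

Let $K=C_1\nu$, and suppose that $m(s_2)+Ks_2<m(s_1)+Ks_1$ for some $s_1<s_2$. Then $u+\Psi_\nu(D_y)+Kt$ attains its minimum over $\bar B(y,r)\times[s_1,s_2]$ at some $(x,t)$ with $t>s_1$ and $x\in B(y,r)$. If $C_1$ is large, \eqref{offvertex} forces $x=y$. Put
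$$v(z)=\min_{s_1\le s\le s_2}\big(u(z,s)+Ks\big).$$
Then $v\ge v(y)-\Psi_\nu(D_y)$. On a small ball $\bar B(y,\epsilon)$, the minimum defining $v$ is not attained at $s=s_1$.

Choose a structural $A$ with $\Psi_{A\nu}(0.9\epsilon)\ge2\Psi_\nu(1.01\epsilon)$. For $y'$ close to $y$, the function $v+\Psi_{A\nu}(D_{y'})$ is smaller at $y'$ than anywhere on $\{d(\cdot,y)=\epsilon\}$. So its minimum over $\bar B(y,\epsilon)$ is interior. By \eqref{offvertex} the minimum is attained at $y'$, provided $C_1>CA$. Therefore
$$|v(z)-v(z')|\le\Psi_{A\nu}(2d(z,z'))=o(d(z,z'))$$
for $z,z'$ near $y$, and $v$ is constant near $y$. It follows that $u+Kt$ has a local minimum, relative to the past, at $(y,t)$. This contradicts (iii).
\end{proof}

\begin{cor}\label{persist}
Let $u\ge0$ be a supersolution in $\bar B(y,r)\times[t_0,t]$, with $u(\cdot,t_0)\ge\omega>0$ on $\bar B(y,r)$. Then
$$u(y,t)\ge\omega-C\,\frac{g(\omega/r)}{r}(t-t_0)=\omega\Big(1-C\frac{t-t_0}{\tau(\omega,r)}\Big).$$
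\end{cor}

\begin{proof}
Apply Lemma \ref{slow} to $\min(u,\omega)$, with $\nu$ such that $\Psi_\nu(r/2)=\omega$.
\end{proof}

Next we enlarge a ball of positivity.

\begin{lemma}\label{expand}
There are structural $c_2\in(0,1/8)$ and $C_2$, and for each $\omega,r$ a number $T=T(\omega,r)\in[\tau/C_2,C_2\tau]$, where $\tau=\tau(\omega,r)$, with this property. Let $u\ge0$ be a supersolution in $B(y,40r)\times[t_0,t_1]$, with $\gamma\le c_2\omega/r$ and $u(\cdot,t_0)\ge\omega$ on $B(y,r)$. Then, for $t_0\le t\le\min(t_1,t_0+T)$,
\begin{itemize}
\item[(a)] $u(\cdot,t)\ge c_2\omega$ on $B(y,r/4)$;
\item[(b)] $u(\cdot,t)\ge c_2\omega$ on $B(y,8r)$, if moreover $t\ge t_0+T-\tau/C_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D=D_y$. We describe one step, assuming only that $u(\cdot,t_0)\ge\omega$ on $\{D<r\}$. All assertions refer to times up to $t_1$. By Corollary \ref{persist}, $u\ge\omega/2$ on $B(y,r/3)\times[t_0,t_0+\tau']$, where $\tau'=c\tau$. On $\{r/4\le D\le2r\}\times[t_0,t_0+\tau']$ consider
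$$\varphi=\frac\omega2e^{-2K}\Big(\exp\Big[K\Big(1+\sigma\frac{t-t_0}{\tau'}-\frac Dr\Big)\Big]-1\Big),\qquad 0<\sigma<1 .$$
We have $\varphi\le u$ on the parabolic boundary. Suppose that $u-\varphi$ has a negative minimum. Replacing $D$ by the function $\phi$ of Lemma \ref{regdist} at that point, we obtain a test function, still called $\varphi$. Let $E=\varphi+\frac\omega2e^{-2K}\in[\frac\omega2e^{-3K},\frac\omega2]$. At the minimum point, for a large structural $K$,
$$|X\varphi|\approx\frac\omega r,\qquad \cP^-\varphi\ge\Big(\frac{\lambda K^2}{16}-CK\Big)\frac E{r^2}\ge\frac E{r^2},\qquad \p_t\varphi=\frac{K\sigma E}{\tau'}.$$
Since $G(|X\varphi|)\approx r^2/\tau$, this contradicts (i) when $\sigma$ and $\gamma r/\omega$ are small. Hence $u\ge\varphi$, and so $u(\cdot,t_0+\tau')\ge c\omega$ on $\{D<(1+\sigma/2)r\}$.

Start from $\{D<0.99r\}\subset B(y,r)$ and repeat the step a structural number of times, until the set contains $B(y,16r)$. Then apply Corollary \ref{persist} once more. By \eqref{tau}, each step has a duration comparable to $\tau$, and this duration does not depend on $u$.
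\end{proof}

\section{Main entropy inequality}\label{entropy}

This section is linear. On $\Omega\times\R$ we use the distance $\dd=\max(d(x,y),|t-s|^{1/2})$, whose balls $\cB(P,r)$ are doubling. Integrals without a measure are taken with respect to $dx\,dt$.

\begin{prop}\label{adjoint}
For every $\eta>0$ there is $\epsilon>0$, depending on $\eta$ and the structure, with this property. Let $\mu,\sigma$ be finite nonnegative measures supported in the closure of $\cB(P_0,R)$, and let $a$ be a Borel symmetric matrix with $\lambda\le a\le\Lambda$. Suppose that, for all smooth $\varphi$,
\begin{equation}\label{adjeq}
R^2\Big|\int\Big(\p_t\varphi-\sum a_{ij}X_iX_j\varphi\Big)d\mu\Big|\le\int\big(|\varphi|+R|X\varphi|\big)\,d\sigma .
\end{equation}
Then $\mu(E)\le\eta(\|\mu\|+\|\sigma\|)$ for every Borel set $E$ with $|E|\le\epsilon|\cB(P_0,R)|$.
\end{prop}

We need two lemmas. The first gives nested partitions of unity, a variant of the splines of Auscher and Hyt\"onen \cite{AH}. Let $\mathcal D=\cB(P_0,100R)$ and $r_k=\theta^kR$ for $k\ge0$. Let $\{P_I\}_{I\in\cI_k}$ be a maximal $r_k$-separated subset of $\mathcal D$, and write $\cB_I(A)=\cB(P_I,Ar_k)$.

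\begin{lemma}\label{splines}
For a structural $\theta\le1/100$, there are functions $\chi_I\ge0$ on $\mathcal D$ and numbers $p_{IJ}\ge0$, for $I\in\cI_k$ and $J\in\cI_{k+1}$, such that
\begin{itemize}
\item[(a)] $\sum_{I\in\cI_k}\chi_I=1$, $\ \sum_Ip_{IJ}=1$ and $\chi_I=\sum_Jp_{IJ}\chi_J$;
\item[(b)] $\chi_I=0$ outside $\cB_I(6)$, and $\chi_I\ge c$ on $\cB_I(3)$;
\item[(c)] $p_{IJ}=0$ if $P_J\notin\cB_I(5)$, and $p_{IJ}\ge c$ if $P_J\in\cB_I(4)$;
\item[(d)] $|\chi_I(P)-\chi_I(P')|\le C(\dd(P,P')/r_k)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Normalize the functions $\min\{1,(5-\dd(\cdot,P_I)/r_k)_+\}$, $I\in\cI_k$, to a partition of unity $\zeta_I$. Put $p_{IJ}=\zeta_I(P_J)$ and $T_j\phi=\sum_{J\in\cI_j}\phi(P_J)\zeta_J$. Then
$$\|T_j\phi-\phi\|_\infty\le5r_j\Lip\phi,\qquad \Lip T_j\phi\le C_*\Lip\phi,$$
with $C_*$ independent of $\theta$. The second bound follows from the first at distances $\ge r_j$, and from bounded overlap and $\Lip\zeta_J\le C/r_j$ at smaller distances.

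Choose $\theta$ with $C_*\theta^{1/2}\le1$. The functions $T_{k+j}\cdots T_{k+1}\zeta_I$ have Lipschitz constant at most $C\theta^{-j/2}/r_k$, and consecutive ones differ by at most $C\theta^{j/2}$. So they converge to a function $\chi_I$ satisfying (d). Properties (a) and (c) hold by construction. The support of $\chi_I$ lies within $5\sum_{j\ge k}r_j<6r_k$ of $P_I$. The lower bound in (b) then follows from (a) and (c).
\end{proof}

Let $V=U\times(-1,1)$ and $\beta=1/(4\mathsf s)$. Let $\mathfrak L$ be the family of operators $\cL=\p_s-\sum a_{ij}Y_iY_j$ on $V$, where $\lambda\le a\le\Lambda$ is constant and the $Y_i$ come from Theorem \ref{nsw}. It is precompact in $C^\infty_{\rm loc}$. For a finite signed measure $\xi$ on $V$, put
\begin{align*}
\|\xi\|_*&=\sup\{\langle\xi,\varphi\rangle:\ \varphi\in C_c(\tfrac34V),\ \|\varphi\|_{C^\beta}\le1\},\\
\|\xi\|_\cL&=\sup\{\langle\xi,\cL\varphi\rangle:\ \varphi\in C_c^\infty(\tfrac34V),\ \|\varphi\|_{C^3}\le1\}.
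\end{align*}

\begin{lemma}\label{approx}
There is a structural $C_0$, and for all $M,\delta>0$ a constant $C_{M,\delta}$, with this property. For every $\cL\in\mathfrak L$ and every $\xi$, there is $h$ with $\|h\|_{C^1(\frac12V)}\le C_0\|\xi\|_*$ such that
$$|\langle\xi-h,\psi\rangle|\le\delta\|\xi\|_*+C_{M,\delta}\|\xi\|_\cL$$
for all $\psi$ supported in $\frac12V$ with $\|\psi\|_{C^{2\beta}}\le M$.
\end{lemma}

\begin{proof}
We use H\"ormander's theorem \cite{H} in the following form. If $\cL$ lies in the closure of $\mathfrak L$ and a distribution $h$ solves $\cL^*h=0$ in $\frac34V$, then $h$ is smooth and $\|h\|_{C^1(\frac12V)}\le C_0\|h\|_{H^{-n-2}(\frac23V)}$. The constant is uniform, because the subelliptic estimates depend only on $\lambda$, $\Lambda$ and the bounds in Theorem \ref{nsw}(b); see \cite[Chapter 5]{BB}. The last norm is at most $C\|h\|_*$, and we enlarge $C_0$ accordingly.

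If the lemma fails, there are counterexamples $\cL_j,\xi_j$ to the constants $C_{M,\delta}=j$, with $\|\xi_j\|_*=1$. Taking $h=0$ shows that $\|\xi_j\|_{\cL_j}\to0$. Along a subsequence, $\cL_j\to\cL$, and $\xi_j$ converges weakly$^*$ on the $C^\beta$-closure of $C^\infty_c(\frac34V)$ to a distribution $h$. Then $\cL^*h=0$, so $\|h\|_{C^1(\frac12V)}\le C_0$. The admissible functions $\psi$ form a precompact subset of that closure. Hence $\langle\xi_j-h,\psi\rangle\to0$ uniformly in $\psi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{adjoint}]
Normalize $\|\mu\|+\|\sigma\|=1$, and put
$$v_I=\int_{\mathcal D}\chi_I,\qquad \mu_I=\int\chi_I\,d\mu,\qquad f_I=\frac{\mu_I}{v_I},\qquad a_I=\frac1{\mu_I}\int\chi_I\,a\,d\mu ,$$
with $a_I=\lambda\,\mathrm{Id}$ if $\mu_I=0$. Call $J$ a child of $I$ if $p_{IJ}>0$. If $\mu_I>0$, then $\dd(P_I,P_0)\le7R$, so $v_I\approx|\cB_I(1)|\approx v_J$ for all children $J$.

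\smallskip
\emph{Step 1: entropy and variance.} Define
$$h_I=\sum_Jp_{IJ}\mu_J\log\frac{f_J}{f_I}\ge0,\qquad w_I=\sum_Jp_{IJ}\mu_J|a_J-a_I|^2,$$
both being $0$ if $\mu_I=0$. Let $H_k$ and $W_k$ be their sums over $I\in\cI_k$. By Lemma \ref{splines}(a),
\begin{equation}\label{telescope}
H_k=\sum_{\cI_{k+1}}\mu_J\log f_J-\sum_{\cI_k}\mu_I\log f_I,\qquad W_k=\sum_{\cI_{k+1}}\mu_J|a_J|^2-\sum_{\cI_k}\mu_I|a_I|^2 .
\end{equation}
Since $a$ is bounded, $\sum_kW_k\le C$. Our aim is to prove that $\sum_kH_k\le C$.

Let $\bar f_I$ and $o_I$ be the maximum and the oscillation of $f_J$ over the children of $I$. The expression $\sum_Jp_{IJ}v_J\,(f_J\log(f_J/z)-f_J+z)$ is minimal at $z=f_I$, where it equals $h_I$. Taking $z=\bar f_I$ and using $\log t\le t-1$, we get
\begin{equation}\label{hbound}
h_I\le v_I\,o_I^2/\bar f_I\le v_I\,o_I\le v_I\bar f_I\le C\mu(\cB_I(6)).
\end{equation}
In particular $H_k\le C$ for each $k$. The Pinsker and Cauchy--Schwarz inequalities give
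\begin{equation}\label{pinsker}
\sum_Jp_{IJ}v_J|f_J-f_I|\le(2\mu_Ih_I)^{1/2},\qquad \sum_Jp_{IJ}\mu_J|a_J-a_I|\le(\mu_Iw_I)^{1/2}.
\end{equation}

\smallskip
\emph{Step 2: weak oscillation.} For $I\in\cI_k$ put
$$\tilde h_I=h_I+\sum_{j>k}\theta^{\beta(j-k)}\sum_{K\in\cI_j,\ \cB_K(6)\subset\cB_I(3)}h_K,$$
and define $\tilde w_I$ in the same way. Let $\phi$ be supported in $\cB_I(2)$, with $|\phi|\le1$ and $|\phi(P)-\phi(P')|\le(\dd(P,P')/r_k)^\beta$. We claim that
\begin{equation}\label{weakosc}
\Big|\int\phi\,d\mu-f_I\int\phi\Big|\le C(\mu_I\tilde h_I)^{1/2},\qquad \Big|\int\phi\,(a-a_I)\,d\mu\Big|\le C(\mu_I\tilde w_I)^{1/2}.
\end{equation}
The numbers $S_j=\sum_{J\in\cI_j}f_J\int\phi\chi_J$ converge to $\int\phi\,d\mu$. Since $\sum_Jp_{KJ}v_J(f_J-f_K)=0$,
$$S_{j+1}-S_j=\sum_{K\in\cI_j}\sum_Jp_{KJ}(f_J-f_K)\int(\phi-\phi(P_K))\chi_J .$$
For $j>k$, only indices with $\cB_K(6)\subset\cB_I(3)$ contribute, and for these $\sum_K\mu_K\le\mu(\cB_I(3))\le C\mu_I$. Thus \eqref{pinsker} gives
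$$|S_{j+1}-S_j|\le C\theta^{\beta(j-k)}\Big(\mu_I\sum_Kh_K\Big)^{1/2}.$$
By Lemma \ref{splines}(c) and \eqref{pinsker}, also $|S_{k+1}-f_I\int\phi|\le C(\mu_Ih_I)^{1/2}$. Summing and using Cauchy--Schwarz, we get the first inequality in \eqref{weakosc}. The second is proved identically, with $S_j=\sum_Ja_J\int\phi\chi_J\,d\mu$.

\smallskip
\emph{Step 3: decay.} Let $j_0$ be a large integer and $\delta=\theta^{j_0}$. Constants $C$ do not depend on $j_0$, while constants $C_\delta$ may. Let $K\in\cI_{k+j_0}$ with $\mu_K>0$, and write $P_K=(x_K,t_K)$. Choose $I=I(K)\in\cI_k$ with $\dd(P_I,P_K)<r_k$; then $\mu_I>0$. With $r=r_k/\kappa$, the map
$$\tilde\Theta(z,s)=(\Theta_{x_K,r}(z),\,t_K+r^2s)$$
embeds $V$ in $\cB_I(2)$. Let $\xi$ be the pullback of the measure $(\mu-f_I\,dx\,dt)/\mu_I$. Let $\cL\in\mathfrak L$ be the pullback of $r^2(\p_t-\sum(a_I)_{ij}X_iX_j)$. Put
$$\sigma_I=\sigma(\cB_I(2)),\qquad e=(\tilde h_I/\mu_I)^{1/2},\qquad e'=(\tilde w_I/\mu_I)^{1/2}+\theta^k(1+\sigma_I/\mu_I).$$
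By \eqref{lift} and \eqref{weakosc}, $\|\xi\|_*\le Ce$.

Next let $\varphi$ be admissible for $\|\xi\|_\cL$, and let $\phi=\varphi\circ\tilde\Theta^{-1}$. With $a:X^2\phi=\sum a_{ij}X_iX_j\phi$, we have
$$\mu_I\langle\xi,\cL\varphi\rangle=r^2\!\int(\p_t\phi-a:X^2\phi)\,d\mu+\int(a-a_I):r^2X^2\phi\,d\mu+r^2f_I\!\int a_I:X^2\phi .$$
The first term is at most $C\theta^k\sigma_I$ in absolute value, by \eqref{adjeq}. The second is at most $C(\mu_I\tilde w_I)^{1/2}$, by \eqref{weakosc}. The third is at most $Cr^2\mu_I$, after two integrations by parts. Hence $\|\xi\|_\cL\le Ce'$.

For a child $J$ of $K$, let $\psi_J=(v_I/v_J)\,\chi_J\circ\tilde\Theta$. It is supported within distance $C\delta$ of the origin, and $\|\psi_J\|_{C^{2\beta}}\le C_\delta$. Moreover
$$\langle\xi,\psi_J\rangle=f_J/f_I-1,\qquad \int\psi_J\,\mathcal J=1,$$
where $\mathcal J=|\det D\tilde\Theta|/v_I\approx1$ has bounded gradient. Let $h$ be given by Lemma \ref{approx}, and let $z_0=h(0)/\mathcal J(0)$. Then $|z_0|\le Ce$ and $|\langle h,\psi_J\rangle-z_0|\le C\delta e$. So $|f_J/f_I-1-z_0|\le C\delta e+C_\delta e'$ for every child $J$, and therefore
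$$o_K\le f_I(C\delta e+C_\delta e'),\qquad |\bar f_K/f_I-1|\le Ce+C_\delta e' .$$
If $Ce+C_\delta e'\le1/2$, use $h_K\le2v_Ko_K^2/f_I$. Otherwise use $h_K\le v_Ko_K\le2v_Ko_K(Ce+C_\delta e')$. In both cases Young's inequality gives $h_K\le v_Kf_I(C\delta e^2+C_\delta e'^2)$. When $\theta^k\sigma_I\le\mu_I$, this yields
\begin{equation}\label{decay}
h_K\le\frac{v_K}{v_I}\Big(C\delta\,\tilde h_I+C_\delta\,\tilde w_I+C_\delta\,\theta^k(\mu_I+\sigma_I)\Big).
\end{equation}
When $\theta^k\sigma_I>\mu_I$, \eqref{decay} holds as well, since $h_K\le C\mu_I$ by \eqref{hbound}.

\smallskip
\emph{Step 4: summation.} We have $\sum_{I(K)=I}v_K\le Cv_I$, and the balls $\cB_I(3)$ have bounded overlap. So \eqref{decay} gives
$$H_{k+j_0}\le\sum_{j\ge k}\theta^{\beta(j-k)}\big(C\delta H_j+C_\delta W_j\big)+C_\delta\theta^k .$$
Sum over $k\le N$. Since $H_j\le C$ for all $j$ and $\sum W_j\le C$, we obtain
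$$\sum_{j\le N}H_j\le C\delta\sum_{j\le N}H_j+C_\delta .$$
Fix $j_0$ with $C\delta\le1/2$. Then $\sum_jH_j\le C$. As $|\mathcal D|f_I\le C$ for $I\in\cI_0$, \eqref{telescope} gives the entropy inequality
$$\sum_{J\in\cI_j}\mu_J\log(|\mathcal D|f_J)\le C\qquad\text{for all }j .$$
Since $z\log z\ge-1/e$, the indices with $|\mathcal D|f_J>A$ carry mass at most $C/\log A$, for every $A>1$. The measures $\sum_Jf_J\chi_J\,dx\,dt$ converge weakly to $\mu$. Hence
$$\mu(E)\le A\,\frac{|E|}{|\mathcal D|}+\frac{C}{\log A}$$
for open sets $E$, and then for Borel sets by outer regularity. It remains to choose $A$ large and $\epsilon$ small.
\end{proof}

Only the following dual statement is used later. The bound on $Xw$ corresponds to the term $|X\varphi|$ in \eqref{adjeq}.

\begin{cor}\label{barrier}
For every $\eta>0$ there is $\epsilon>0$, depending on $\eta$ and the structure, with this property. If $Q=\bar B(x,r)\times[-r^2,0]$ and $E\subset Q$ is compact with $|E|\le\epsilon|Q|$, then there is a smooth $w$ such that
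$$|w|+r|Xw|<\eta\ \text{ on }Q,\qquad r^2(\p_tw-\cP^+w)>1\ \text{ on }E .$$
\end{cor}

\begin{proof}
Let $\mathcal A$ be the compact convex set of pairs $(a,b)$ in the definition of $\cP^+$. Consider the pairs $(f_1,f_2)\in C(E\times\mathcal A)\times C(Q)$ such that, for some smooth $w$,
$$f_1>1-r^2(\p_tw-L_{a,b}w),\qquad f_2>|w|+r|Xw|-\eta .$$
They form an open convex set, and we must show that it contains $0$. If it does not, the Hahn--Banach theorem gives nonnegative measures $\pi$ on $E\times\mathcal A$ and $\sigma$ on $Q$, not both zero, such that for all $w$
$$\int\big(1-r^2(\p_tw-L_{a,b}w)\big)d\pi+\int\big(|w|+r|Xw|-\eta\big)d\sigma\ge0 .$$
Taking $w=0$ gives $\eta\|\sigma\|\le\|\pi\|$, so $\pi\neq0$. Let $\mu$ be the projection of $\pi$ to $E$, and let $a(x,t)$ be the conditional mean of $a$. Replacing $w$ by large multiples of $\pm w$, we see that \eqref{adjeq} holds with $R=r$ and with $\sigma+\Lambda\mu$ in place of $\sigma$. For small $\epsilon$, Proposition \ref{adjoint} then gives $\|\mu\|=\mu(E)\le\|\mu\|/2$, a contradiction.
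\end{proof}

\section{Expansion of positivity}\label{positivity}

Because of the threshold $\gamma$, we measure positivity at a finite resolution $\ell>0$. Let $u_\ell(x,t)$ be the infimum of $u(\cdot,t)$ over the points of $B(x,\ell)$ at which it is defined. The important constants below do not depend on $\ell$.

\begin{lemma}\label{degiorgi}
There is a structural $\epsilon_0>0$ with this property. Let $u\ge0$ be a supersolution in $Q=B(y_0,r)\times(t_0-\tau,t_0]$, where $\tau=\tau(\omega,r)$, and let
$$\gamma\le\epsilon_0\,\frac\omega r\Big(\frac\ell r\Big)^{1/(p_1-1)}.$$
If the set $E=Q\cap\{u_\ell\le\omega\}$ satisfies $|E|\le\epsilon_0|Q|$, then $u(y_0,t_0)\ge\omega/2$.
\end{lemma}

\begin{proof}
Suppose that $u(y_0,t_0)<\omega/2$. Let $\bar u=\min(u,\omega)$, and choose $\nu\approx\omega/\tau$ so that $\Psi=\Psi_\nu$ satisfies $\Psi(r/5)=\omega$. Choose a structural $\delta<1/4$ with $\Psi(2\delta r)\le\omega/4$ and $C_1\nu\delta\tau<\omega/4$. Fix $y\in B(y_0,\delta r)$, and let
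$$m(t)=\min_{\bar B(y,r/4)}\big(\bar u(\cdot,t)+\Psi(D_y)\big)\in[0,\omega].$$
Every minimum point satisfies $D_y\le r/5$, so Lemma \ref{slow} applies. Since $m(t_0)\le3\omega/4$, we get $m<\omega$ on $I=[t_0-\delta\tau,t_0]$.

\smallskip
\emph{Step 1: contact times.} Fix a structural $K\ge C_1$ with $K\nu\delta\tau\ge2\omega$. Call $t\in I$ a contact time if
\begin{equation}\label{contact}
m(t')\ge m(t)-K\nu(t-t')\qquad\text{for all }t'\in[t_0-\tau/2,t].
\end{equation}
These are the times in $I$ at which $m(t)-K\nu t$ equals its running minimum, started at $t_0-\tau/2$. By Lemma \ref{slow}, the running minimum is Lipschitz with constant $2K\nu$. It is locally constant away from contact times. As $0\le m\le\omega$, it decreases along $I$ by at least $K\nu\delta\tau-\omega\ge K\nu\delta\tau/2$. So the set of contact times has measure at least $\delta\tau/4$.

\smallskip
\emph{Step 2: density of $E$ near a contact.} Let $t$ be a contact time, let $x$ be a minimum point for $m(t)$, and put $\rho=d(x,y)$. If $\rho<\ell$, then $(y,t)\in E$. Assume that $\rho\ge\ell$, and put
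$$\omega'=\Psi(\rho),\qquad k=G(\omega'/\rho),\qquad r'=c'\rho,\qquad Q'=\bar B(x,r')\times[t-r'^2/k,t].$$
By \eqref{profile}, $k\omega'/\rho^2\approx\nu$. So we can fix a structural $c'\le c_0$ with $r'^2/k\le\tau/4$. We claim that
\begin{equation}\label{density}
|E\cap Q'|\ge c|Q'| .
\end{equation}
With $\phi$ from Lemma \ref{regdist}, define
$$\varphi(z,t')=m(t)-\Psi(\phi(z))-\Big(K\nu+\frac{k\omega'}{r'^2}\Big)(t-t').$$
By \eqref{contact}, on $Q'$ we have
$$\bar u-\varphi\ge\Psi(\phi)-\Psi(D_y)+k\omega'(t-t')/r'^2 .$$
Thus $\bar u-\varphi$ is nonnegative and vanishes at $(x,t)$. By \eqref{support}, it is at least $c_3\omega'$ on the parabolic boundary of $Q'$, and we may assume that $c_3\omega'\le\Psi(\rho/2)$. On the compact set $E'=Q'\cap\{\bar u-\varphi\le c_3\omega'\}$ we then have $\bar u\le m(t)<\omega$. Hence $E'\subset E$.

On $Q'$ we have $|X\varphi|\approx\omega'/\rho$. So there is a structural $C_3\geq1$ such that $G(s)/k\in[1/C_3,C_3]$ whenever $s$ is within a factor $2$ of a value of $|X\varphi|$. Let $\tilde\cP^+$ be the maximal operator with constants $\lambda/C_3$ and $C_3\Lambda$. Let $A$ be a large structural constant, fixed below. Choose $\eta$ so that $A\eta<c_3/2$ and $A\eta\omega'/r'\le\frac12\min_{Q'}|X\varphi|$.

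If $|E'|/|Q'|$ is small enough, Corollary \ref{barrier}, applied in the time variable $k(t'-t)$, gives $w$ with
$$|w|+r'|Xw|<\eta\ \text{ on }Q',\qquad \p_tw-k\tilde\cP^+w>k/r'^2\ \text{ on }E'.$$
The function $\bar u-\varphi+A\omega'w$ is less than $c_3\omega'/2$ at $(x,t)$. It is greater than $c_3\omega'/2$ outside $E'$ and on the parabolic boundary. So it attains its minimum over $Q'$ at a point of $E'$ off the parabolic boundary. There the test function $\varphi-A\omega'w$ has horizontal gradient of size
$$s\approx\Psi'(\rho)\ge c\,\frac\omega r\Big(\frac\ell r\Big)^{1/(p_1-1)},$$
so that $s>\gamma$ if $\epsilon_0$ is small. Condition (i) gives
$$\p_t\varphi-A\omega'\p_tw\ge G(s)\big(\cP^-\varphi-A\omega'\cP^+w\big)\ge G(s)\cP^-\varphi-A\omega'k\,\tilde\cP^+w .$$
Hence $A\omega'k/r'^2\le\p_t\varphi-G(s)\cP^-\varphi\le C\omega'k/r'^2$, with $C$ independent of $A$ and $\eta$. This is false for $A>C$, and \eqref{density} follows.

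\smallskip
\emph{Step 3: maximal functions.} Let $M_x$ and $M_t$ be the Hardy--Littlewood maximal operators over balls of radius at most $r$ and over intervals, respectively. We have $B(x,r')\subset B(y,2\rho)$, and these balls have comparable measure. So \eqref{density} gives $M_xM_t\mathbf 1_E(y,t)\ge c$. By Steps 1 and 2 and Fubini's theorem,
$$\big|E\cup\{M_xM_t\mathbf 1_E\ge c\}\big|\ge\tfrac14\delta\tau\,|B(y_0,\delta r)|\ge c|Q| .$$
Both operators are bounded on $L^2$, so $|E|\ge c|Q|$. This contradicts the hypothesis if $\epsilon_0$ is small.
\end{proof}

We now pass from density close to $1$ to density $1/2$.

\begin{prop}\label{expansion}
There are structural $\delta,c_4\in(0,1)$ and $N_0$, and for each $\omega,r$ a number $S\in(0,N_0\tau]$, where $\tau=\tau(\omega,r)$, with this property. Let $u\ge0$ be a supersolution in $B(y_0,N_0r)\times[t_0-\delta\tau,t_0+S]$, and let
$$0<\ell\le c_4r,\qquad \gamma\le c_4\,\frac\omega r\Big(\frac\ell r\Big)^{1/(p_1-1)}.$$
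If $u_\ell>\omega$ on at least half of $B(y_0,r)\times(t_0-\delta\tau,t_0)$, then $u(\cdot,t_0+S)\ge c_4\omega$ on $B(y_0,r)$.
\end{prop}

\begin{proof}
It suffices to find $y\in B(y_0,2r)$ such that
\begin{equation}\label{topball}
u(\cdot,t_0)\ge c_*\omega\quad\text{on }B(y,c_*r),
\end{equation}
with $c_*$ structural. Indeed, a structural number of applications of Lemma \ref{expand}(b) then gives the conclusion, after a time $S$ that does not depend on $u$.

Put $I=(t_0-\delta\tau,t_0)$, $\omega_k=(c_2/4)^k\omega$ and
$$Q_k=B(y_0,(2-2^{-k})r)\times I,\qquad F_k=Q_k\cap\{u_\ell>\omega_k\}.$$
The sets $F_k$ increase, and $|F_0|\ge2\sigma|B(y_0,2r)\times I|$ for a structural $\sigma>0$. We shall show that, unless \eqref{topball} holds,
\begin{equation}\label{gain}
|F_{k+1}|\ge(1+\epsilon_1)|F_k|\qquad\text{for }0\le k<k_0 .
\end{equation}
Here $\epsilon_1$ is structural and independent of $k_0$ and $\delta$. We choose $k_0$ with $2\sigma(1+\epsilon_1)^{k_0}>1$, so that \eqref{gain} is impossible. The constants $\delta$, $c_*$ and $c_4$ are chosen afterwards, in this order. For small $c_4$, the hypotheses on $\gamma$ in Lemmas \ref{expand} and \ref{degiorgi} hold at all the levels and radii used below.

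Fix $k<k_0$ and write $h=\omega_k$. The set $F_k'=F_k\cap\{t<t_0-\sigma\delta\tau\}$ has at least half the measure of $F_k$. For $(y,t)\in F_k'$ define
$$r_j=2^j\ell,\qquad \tau_j=\tau(h/2,r_j),\qquad s_0=t,\qquad s_{j+1}=s_j+T(h/2,r_j).$$
By \eqref{tau}, $s_{j+1}-t\le C\tau_j$. Say that \emph{stage $j$ is reached} if $s_j\le t_0$ and $u(\cdot,s_j)\ge h/2$ on $B(y,r_j)$. Stage $0$ is reached. If stage $j\ge1$ is reached, then $\tau_{j-1}\le C_2\delta\tau$. So, if $\delta$ and $c_4$ are small, every stage that is reached has
\begin{equation}\label{smallrad}
r_j\le2^{-k_0-10}r .
\end{equation}
Suppose that stage $j$ is reached. There are three cases.

\smallskip
\emph{Case 1: $s_{j+1}>t_0$.} Then $\sigma\delta\tau\le C\tau_j$, so $r_j$ is at least a structural multiple of $r$. Lemma \ref{expand}(a) gives $u(\cdot,t_0)\ge c_2h/2$ on $B(y,r_j/4)$, and \eqref{topball} holds.

\smallskip
In the other two cases $s_{j+1}\le t_0$. Let
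$$Z=B(y,4r_j)\times(s_{j+1}-\tau_j/C_2,\,s_{j+1}).$$
By \eqref{smallrad}, $Z\subset Q_{k+1}$. Since $\ell\le r_j$, Lemma \ref{expand}(b) gives $u_\ell\ge c_2h/2>\omega_{k+1}$ on $Z$. Thus $Z\subset F_{k+1}$.

\smallskip
\emph{Case 2: $|Z\cap\{u_\ell\le h\}|\le\epsilon_2|Z|$.} Choose $c$ with $\tau(h,cr_j)\le\tau_j/C_2$. For $z\in B(y,2r_j)$, the cylinder $B(z,cr_j)\times(s_{j+1}-\tau(h,cr_j),s_{j+1})$ lies in $Z$ and has comparable measure. If $\epsilon_2$ is small, Lemma \ref{degiorgi} gives $u(z,s_{j+1})\ge h/2$. So stage $j+1$ is reached. Note that $\epsilon_2$ does not depend on $k$, $k_0$ or $\delta$.

\smallskip
\emph{Case 3: $|Z\cap\{u_\ell\le h\}|>\epsilon_2|Z|$.} Then $|Z\cap(F_{k+1}\setminus F_k)|\ge\epsilon_2|Z|$.

\smallskip
By \eqref{smallrad}, Case 2 cannot repeat forever. So if \eqref{topball} fails, every $(y,t)\in F_k'$ ends in Case 3. It is then the center of a cylinder
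$$Z^*=B(y,4r_j)\times(t-C\tau_j,t+C\tau_j)\supset Z\quad\text{with}\quad|Z^*\cap(F_{k+1}\setminus F_k)|\ge c|Z^*| .$$
Both $r_j$ and $\tau_j$ increase with $j$. Select a maximal disjoint family of these cylinders, starting with the largest $j$. Doubling their radii and their lengths, we obtain a cover of $F_k'$. Hence $|F_k|\le2|F_k'|\le C|F_{k+1}\setminus F_k|$, with $C$ independent of $k$, $k_0$ and $\delta$. This is \eqref{gain}.
\end{proof}

\section{H\"older continuity of solutions}\label{proofholder}

Proposition \ref{expansion} applies only if the high and the low values of $u$ are separated at some positive resolution. We obtain such a separation by maximizing a two-point function, as in the method of Ishii and Lions \cite{IL}.

\begin{proof}[Proof of Theorem \ref{holder}]
Fix $(x_1,t_1)\in B(x_0,R/2)\times(t_0-\tau/2,t_0]$. For $x,y\in\bar B(x_1,R/3)$ and $t\in[t_1-\tau/3,t_1]$, let
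$$W(x,y,t)=|u(x,t)-u(y,t)|-L\omega\Big(\frac{d(x,y)}R\Big)^\alpha-8\omega\Big(\frac{d(x,x_1)}R+\frac{t_1-t}\tau\Big).$$
We claim that $W\le0$ for suitable structural $\alpha$ and $L$. Taking $x=x_1$ and $t=t_1$ then gives the estimate in space. We set $\eta=c_4/100$, and choose constants $K$, $\alpha$, $L$ in this order.

\smallskip
\emph{Step 1: the extremal scale.} Suppose that $W$ has a positive maximum at $(\bar x,\bar y,\bar t)$. We may assume that $u(\bar x,\bar t)>u(\bar y,\bar t)$. Then $d(\bar x,x_1)<R/8$ and $t_1-\bar t<\tau/8$. Put
$$r=d(\bar x,\bar y)>0,\qquad \omega_1=L\omega(r/R)^\alpha<\omega,\qquad \tau_1=\tau(\omega_1,r).$$
Then $r\le R/L$ and $\omega_1/r\ge L\omega/R$. Since $\tau_1/\omega_1=r/g(\omega_1/r)$ and $g$ increases,
\begin{equation}\label{small}
\frac{\omega r}{R}\le\frac{\omega_1}L,\qquad \frac{\omega\tau_1}{\tau}\le\frac{\omega_1}L,\qquad \gamma\le\frac{\omega_1}{Lr}.
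\end{equation}
Let $I$ be the time interval of Proposition \ref{expansion} for the amplitude $\omega_1/8$ and the radius $2r$, translated so that it ends at $\bar t$. Then $|I|\le C\tau_1$. If $L$ is large in terms of $K$, the cylinder $Q'=\bar B(\bar x,Kr)\times I$ lies in $\bar B(x_1,R/3)\times[t_1-\tau/3,t_1]$. On $Q'$ consider the supersolutions
$$v^-=u-u(\bar y,\bar t)+F(t-\bar t),\qquad v^+=u(\bar x,\bar t)-u+F(t-\bar t).$$
By maximality and \eqref{small}, for $(z,t),(z',t)\in Q'$,
$$v^-(z,t)+v^+(z',t)\ge\omega_1\Big(1-\Big(\frac{d(z,z')}r\Big)^\alpha-\frac{CK}L\Big).$$
Define $\ell$ by $(2\ell/r)^\alpha=1/4$. Choose $\alpha$ so that $(2K)^\alpha\le1+\eta/2$ and $\ell\le c_4r$. Then choose $L$ so that $CK/L\le\eta/2$. We obtain
\begin{equation}\label{twophase}
v^-(z,t)+v^+(z',t)\ge\begin{cases}-\eta\omega_1&\text{always},\\ \omega_1/2&\text{if }d(z,z')\le2\ell .\end{cases}
\end{equation}

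\smallskip
\emph{Step 2: a lower bound in the past.} Take $\nu=c\,\omega_1/\tau_1$, with $c$ so small that $C_1\nu|I|\le\eta\omega_1$ and $\Psi_\nu(2r)\le\eta\omega_1$. Now fix $K\ge2N_0+2$ such that $\Psi_\nu(Kr/2)\ge10\eta\omega_1$. By \eqref{profile}, $K$ is structural and independent of $\alpha$ and $L$. Let
$$m^\pm(t)=\min_{\bar B(\bar x,Kr)}\big(v^\pm(\cdot,t)+\Psi_\nu(D_{\bar x})\big).$$
Each of $v^\pm(\cdot,\bar t)$ vanishes at a point of $\bar B(\bar x,r)$, so $m^\pm(\bar t)\le\eta\omega_1$.

Suppose that both $m^\pm\le3\eta\omega_1$ on an interval $[t',\bar t]\subset I$. By \eqref{twophase}, both $v^\pm\ge-4\eta\omega_1$ at these times. So the minima are not attained on $\{d(\cdot,\bar x)=Kr\}$, and Lemma \ref{slow} gives $m^\pm(t')\le2\eta\omega_1$. By continuity, $m^\pm\le2\eta\omega_1$ on all of $I$. Using \eqref{twophase} again,
$$\tilde v^\pm:=v^\pm+3\eta\omega_1\ge0\quad\text{on }Q'.$$

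\smallskip
\emph{Step 3: the contradiction.} By \eqref{twophase}, $\tilde v^-_\ell+\tilde v^+_\ell\ge\omega_1/2$. So one of $\tilde v^\pm_\ell$ exceeds $\omega_1/8$ on at least half of the cylinder that appears in the hypothesis of Proposition \ref{expansion}. By \eqref{small}, the condition on $\gamma$ there holds if $L$ is large in terms of $\alpha$. Hence one of $\tilde v^\pm(\cdot,\bar t)$ is at least $c_4\omega_1/8$ on $B(\bar x,2r)$. But each of them takes the value $3\eta\omega_1<c_4\omega_1/8$ in that ball. This proves that $W\le0$.

\smallskip
\emph{Step 4: regularity in time.} Let $x\in B(x_0,R/2)$, $t_0-\tau/2<s<t\le t_0$ and $\rho\le R/4$. Apply Corollary \ref{persist} on $\bar B(x,\rho)\times[s,t]$ to the functions $\pm u-\inf_Q(\pm u)+F(\cdot-s)$. Together with the spatial estimate at time $s$, this gives
\begin{align*}
|u(x,t)-u(x,s)|&\le L\omega\Big(\frac\rho R\Big)^\alpha+\Big(C\frac{g(\omega/\rho)}\rho+F\Big)(t-s)\\
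&\le C\omega\Big[\Big(\frac\rho R\Big)^\alpha+\Big(\frac R\rho\Big)^{p_2}\frac{t-s}\tau\Big].
\end{align*}
Take $\rho=\frac R4((t-s)/\tau)^{1/(p_2+1)}$. The theorem follows, with $\alpha/(p_2+1)$ in place of $\alpha$.
\end{proof}

\section{The intrinsic Harnack inequality}\label{proofharnack}

With Theorem \ref{holder} and Lemma \ref{expand} available, we can follow the classical scheme of \cite{DB,DGV}.

\begin{proof}[Proof of Theorem \ref{harnack}]
Since $p_1\ge2$, the function $\tau(\cdot,r)$ is nonincreasing. Define $\beta\geq1$ by $8^{-\beta}=c_2$. For $s\in[0,1]$, let $M(s)$ be the maximum of $u$ on
$$Q(s)=\bar B(x_0,sr)\times[t_0-s\tau,t_0].$$
Let $s_0<1$ maximize $(1-s)^\beta M(s)$. Then $h=M(s_0)\ge\omega(1-s_0)^{-\beta}$, and $u\le2^\beta h$ on $Q(\frac{1+s_0}2)$.

Choose $(x_1,t_1)\in Q(s_0)$ with $u(x_1,t_1)=h$, and let $\rho=(1-s_0)r/2$. As $\tau(2^\beta h,\rho)\le\tau(\omega,\rho)\le\tau\rho/r$,
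$$B(x_1,\rho)\times(t_1-\tau(2^\beta h,\rho),t_1]\subset Q\big(\tfrac{1+s_0}2\big).$$
Theorem \ref{holder}, applied with a slightly larger $\Omega_0$, gives a structural $\delta\in(0,1)$ such that $u(\cdot,t_1)\ge h/2$ on $B(x_1,\delta\rho)$.

Apply Lemma \ref{expand}(b) repeatedly, with radii $\rho_i=8^i\delta\rho$ and levels $h_i=8^{-\beta i}h/2$, until $\rho_i\in[8r,64r)$. All these levels satisfy
$$h_i\ge\Big(\frac{\delta\rho}{64r}\Big)^\beta\frac h2\ge c_5\omega .$$
So the condition on $\gamma$ holds if $\gamma r/\omega$ is small. The total time used is at most $C_2\sum_i\tau(c_5\omega,\rho_i)\le N\tau$, where we fix a structural $N\ge400$. Thus $u(\cdot,t_2)\ge c_5\omega$ on $B(x_1,8r)$ for some $t_2\in[t_0-\tau,t_0+N\tau]$.

Now apply Lemma \ref{expand} repeatedly with the fixed radius $8r$ and the levels $c_2^ic_5\omega$. Each application lasts at least $\tau(\omega,8r)/C_2\ge\tau/C_2$. Throughout it, $u$ stays above the next level on $B(x_1,2r)\supset B(x_0,r)$. The time $t_0+N\tau$ is therefore reached after a structural number of applications. Hence $u(\cdot,t_0+N\tau)\ge c\omega$ on $B(x_0,r)$.
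\end{proof}

\section{Concluding remarks and some open problems}

A smooth change of orthonormal frame only modifies $b$. Both theorems therefore hold locally on every sub-Riemannian manifold, and in particular on the contact manifolds considered in \cite{CCZ}.

The stationary case extends the theorem of Imbert and Silvestre \cite{IS} to H\"ormander vector fields.

\begin{cor}
There are structural $N,C,\alpha,R_0$ with this property. Let $x_0\in\Omega_0$ and $r\le R_0$. Let $u\ge0$ be continuous in $B(x_0,Nr)$ and satisfy $\cP^-u\le0\le\cP^+u$ in the viscosity sense, for test functions with $|X\varphi|>\gamma$ at the contact point. Then
$$\sup_{B(x_0,r)}u+r^\alpha\sup_{x\ne y\in B(x_0,r)}\frac{|u(x)-u(y)|}{d(x,y)^\alpha}\le C\Big(\inf_{B(x_0,r)}u+\gamma r\Big).$$
\end{cor}

\begin{proof}
Regard $u$ as a function of $(x,t)$, and take $G=1$, $F=0$. A test function as in Definition \ref{def} has $\p_t\varphi\ge0$ at the contact point, and $\cP_0^-\varphi\le0$ always. So $u$ is a solution. Theorem \ref{harnack}, with radius $3r$ and center at any point of $B(x_0,2r)$, bounds $\sup_{B(x_0,2r)}u$ by the right-hand side. Theorem \ref{holder} then bounds the seminorm.
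\end{proof}

The following questions are left open here.
\begin{enumerate}
\item We prove the Harnack inequality only for $p\ge2$. What is the exact range of $p<2$ in which it holds for \eqref{model}? We expect the range to depend on $\Lambda/\lambda$.
\item Can the bounded term $f$ be replaced by one in $L^m$, for a large finite $m$?
\item For $\gamma>0$, condition (ii) bounds the speed of the equation where the gradient is small. Without it, any function of time solves the equation, so no estimate in time can hold. Does the spatial estimate in Theorem \ref{holder} survive?
\item Can these results be used to prove H\"older continuity of $Xu$ for the autonomous equation $\p_tu=|Xu|^{p-2}\mathcal F(X^2u)$?
\end{enumerate}

\end{document}
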